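# Finite-time blow-up for viscous non-resistive MHD in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unforced, incompressible, viscous, non-resistive MHD equations on $\mathbb R^2$ and $\mathbb R^3$ develop singularities in finite time from arbitrarily small data in a class where the problem is locally well posed. The fluid starts at rest. The initial magnetic field is compactly supported, Hölder continuous, and smooth except at one point. The magnetic field blows up at that point at the rate $(T-t)^{-1/2}$, while the velocity stays small in a Hölder norm with exponent as close to one as desired.

## 1. Introduction

We study the system

$$
\partial_tu+u\cdot\nabla u-\Delta u+\nabla P=B\cdot\nabla B,\qquad
\partial_tB+u\cdot\nabla B=B\cdot\nabla u,\qquad
\operatorname{div}u=\operatorname{div}B=0
\tag{1.1}
$$

on $\mathbb R^d$, $d\in\{2,3\}$. With magnetic diffusion, strong solutions are global in the plane, and global for small data in three dimensions [ST]. Whether strong solutions of (1.1) are global is a long-standing question, even in the plane and for small data.

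### Previous results

*Local theory.* Local existence and uniqueness hold in $H^s\times H^s$ for $s>d/2$ (Fefferman, McCormick, Robinson and Rodrigo [F1]). This was extended down to $H^{s-1}\times H^s$ in [F2, Li], and to $\dot B^{d/q-1}_{q,1}\times\dot B^{d/q}_{q,1}$, $q\le 2d$, in [CMRR, LTY]. Constantin [Co] and Constantin–La [CL] treated the Hölder class $C^{1,\alpha}\times C^\alpha$.

*Global theory.* Global solutions are known near a nonzero uniform magnetic field; see for example [LXZ, AZ].

*Negative results.* Chen–Nie–Ye [CNY], Ban–Guo–Guo [BGG] and Wang [W] proved norm inflation in spaces outside the range of the local theory. In particular, [W] shows that the velocity exponent $s-1$ is sharp. These results do not produce a strong solution that breaks down. The instantaneous blow-up in [I] is a non-uniqueness phenomenon.

In three dimensions, every Navier–Stokes singularity is an MHD singularity with $B=0$. Such singularities were announced in 2026 with smooth forcing by OpenAI (see [LR]), and without forcing by Alpöge and Buckmaster (as reported in [R]). Navier–Stokes singularities cannot occur in the plane, from small data without forcing, or with bounded velocity.

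### The result

Let $0<\alpha<1$. A **$C^\alpha$ solution** on $[0,T)$ is a pair of continuous fields with

$$
u\in L^\infty(0,T';C^{1,\alpha}\cap L^2),\qquad B\in L^\infty(0,T';C^{\alpha}\cap L^2)\qquad\text{for all }T'<T,
$$

which solves (1.1) in distributions with $P=(-\Delta)^{-1}\operatorname{div}\operatorname{div}(u\otimes u-B\otimes B)$. Such solutions are determined by their data. We include a short proof in Section 6.

**Theorem 1.** *Let $d\in\{2,3\}$, $0<\eta<1$ and $d<q<\infty$. There are $\alpha\in(0,1)$, $s>d/q$, positive constants $\mu_0,c,C$, and a compactly supported divergence-free field*

$$
B_*\in C^\alpha\cap B^s_{q,\infty}\cap H^{d/2-\eta},\qquad B_*\in C^\infty(\mathbb R^d\setminus\{0\}),
$$

*with the following property. For every $0<\mu\le\mu_0$, the $C^\alpha$ solution of (1.1) with data $(u_0,B_0)=(0,\mu B_*)$ has a finite maximal existence time $T\in[c\mu^{-2},C\mu^{-2}]$. For $0\le t<T$,*

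$$
\frac{c}{\sqrt{T-t}}\le\|B(t)\|_\infty\le\frac{C}{\sqrt{T-t}},\qquad
\frac{c}{T-t}-C\mu^2\le\|\nabla u(t)\|_\infty\le\frac C{T-t},
\tag{1.2}
$$

$$
\|u(t)\|_{C^{1-\eta}}\le C\mu^2,\qquad |B(t,x)|\le C\mu|x|^{-\eta}.
\tag{1.3}
$$

*The field $B$ is bounded in $B^s_{q,\infty}$ on compact subintervals of $[0,T)$. For every $r>0$, all spatial derivatives of $(u,B)$ are bounded on $[0,T)\times\{|x|>r\}$.*

To our knowledge, this is the first finite-time singularity for (1.1) in the plane, and the first from small data in either dimension. By (1.3), boundedness of the velocity does not prevent blow-up in this class.

**Corollary 2.** *Let $d\in\{2,3\}$.*

1. *For every $\gamma<d/2$, there are data $(0,B_0)$ with $\|B_0\|_{H^\gamma}$ arbitrarily small whose $C^\alpha$ solutions blow up in an arbitrarily short time.*
2. *For $0<\mu\le\mu_0$, there are fields $B_0^N\in C_c^\infty$ converging to $\mu B_*$ in $C^\alpha\cap B^s_{q,\infty}\cap H^{d/2-\eta}$ such that the smooth solutions with data $(0,B_0^N)$ satisfy $\|B^N(t_N)\|_\infty\to\infty$ at times $t_N\le C\mu^{-2}$. Thus smooth solutions obey no a priori $L^\infty$ bound in terms of time and these norms of the data.*

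The exponent $\alpha$ is small, as in Elgindi's theorem for the Euler equations [E]. Our field $B_*$ is not in $H^{d/2}$, and we do not settle the problem for $C^\infty$ data or for data in $H^s$ with $s>d/2$.

### The mechanism

The initial field is a sum of disjoint layers accumulating at a hyperbolic stagnation point. Outer layers stretch inner layers along $e_1$. The tension of a stretched layer then adds to the strain on the layers inside it.

In the plane, stretching a single magnetic island increases its field but not the order of magnitude of the strain it induces. We therefore make each layer a thin column of very many small islands. The flow flattens the column into a laminate in which the tensions of all the islands add. The strain induced by successive layers grows, although their initial amplitudes decay.

The field in a layer oscillates at an unbounded frequency, so we do not estimate its gradient. We track only particle positions, $B$, and the Lorentz force $B\cdot\nabla B$. These quantities satisfy closed estimates that are uniform in the frequency.

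Accumulating strain from many scales at a symmetric point is an idea from the Euler equations [KS, E]. Disjoint layers were used by Córdoba, Martínez-Zoroa and Zheng [CMZ], and forward in time by Bang and Cheskidov [BC]. Differentiating only along a transported field goes back to Chemin [Ch]. Our subtraction of the Stokes velocity is in the spirit of Hoff [H].

## 2. Preliminaries

### Rescaling and smooth solutions

If $(u,B)$ solves

$$
\mu^2(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla P=B\cdot\nabla B,\qquad
\partial_tB+u\cdot\nabla B=B\cdot\nabla u,
\tag{2.1}
$$

with both fields divergence-free, then $(\mu^2u,\mu B)(\mu^2t,x)$ solves (1.1). Until Section 6 we work with (2.1) and the data $(0,B_*)$.

For divergence-free data in $H^k\times H^k$, $k>d/2$, there is a unique local solution, with lifespan bounded below in terms of the norm of the data [F1, Theorem 1.1]. Let $E_k=\mu^2\|u\|_{H^k}^2+\|B\|_{H^k}^2$ for an integer $k$. The Moser product inequality gives

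$$
\dot E_k+2\|\nabla u\|_{H^k}^2\le C_k\|\nabla u\|_\infty E_k+C_k\|B\|_\infty\|B\|_{H^k}\|\nabla u\|_{H^k}.
$$

Hence a solution with $C_c^\infty$ data continues in every $H^k$ as long as $\|\nabla u\|_\infty+\|B\|_\infty$ stays bounded.

### Symmetry

Write $x=(x_1,x')$ and set

$$
\kappa=\frac1{d-1},\qquad H=\operatorname{diag}(1,-\kappa I_{d-1}).
$$

Let $\Gamma$ be the group of signed permutation matrices that preserve the $x_1$-axis. Put

$$
\mathcal C=\{y_1>0,\ y_2>0\}\quad(d=2),\qquad \mathcal C=\{y_1>0,\ 0<y_2<y_3\}\quad(d=3).
$$

The open chambers $g\mathcal C$, $g\in\Gamma$, are pairwise disjoint.

A vector field $v$ is *equivariant* if $v(gx)=gv(x)$ for all $g\in\Gamma$. By uniqueness, (2.1) preserves equivariance. If $v$ is equivariant, $C^1$ and divergence-free, then

$$
v(0)=0,\qquad v_1(0,x')=0,\qquad \nabla v(0)=\partial_1v_1(0)\,H.
\tag{2.2}
$$

### The Stokes kernel and the profile

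Let $\mathbb P$ be the Leray projector. The kernel of $(-\Delta)^{-1}\mathbb P$ is

$$
G_{ij}=\frac1{4\pi}\Big(-\delta_{ij}\log|x|+\frac{x_ix_j}{|x|^2}\Big)\quad(d=2),\qquad
G_{ij}=\frac1{8\pi}\Big(\frac{\delta_{ij}}{|x|}+\frac{x_ix_j}{|x|^3}\Big)\quad(d=3).
$$

The operator $\mathcal T=(-\Delta)^{-1}\mathbb P\operatorname{div}$ has a kernel bounded by $C|x|^{1-d}$, and $\nabla\mathcal T$ is bounded on $L^r$ for $1<r<\infty$.

Let $K_{ij}=\partial_1\partial_jG_{1i}$. These functions are even and homogeneous of degree $-d$. For a profile $\chi$ define

$$
\Phi(z)=e^{2z}\int K_{11}(e^{zH}y)\,\chi(y)^2\,dy .
$$

This is the strain at the origin produced by the stress $\chi^2e_1\otimes e_1$ after deformation by $e^{zH}$.

**Lemma 3.** *There is $C_0\ge1$, depending only on $d$, with the following property. For every $Z>0$ there is a $\Gamma$-invariant $\chi\in C_c^\infty(\bigcup_g g\mathcal C)$ such that*

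$$
|\Phi(z)|\le C_0e^{2z}\quad(z\le0),\qquad |\Phi(z)-1|\le\tfrac14\quad(0\le z\le Z).
$$

*Proof.* Fix a nonzero $\Gamma$-invariant function $\phi(y')\in C_c^\infty(\mathbb R^{d-1})$ whose support avoids the chamber walls in the $y'$ variables. In particular, it vanishes near $y'=0$. Let $\chi=h(y_1)\phi(y')$ with $h$ even, and put $m=e^{(1+\kappa)z}$. Since $1+\kappa=d\kappa$, homogeneity gives

$$
K_{ij}(e^{zH}y)=mK_{ij}(my_1,y').
\tag{2.3}
$$

Therefore

$$
\Phi_h(z)=e^{2z}\int K_{11}(x)\,h(x_1/m)^2\phi(x')^2\,dx .
$$

Because $K_{11}\phi^2$ is integrable,

$$
|\Phi_h(z)|\le Ce^{2z}\|h\|_\infty^2,\qquad
|\Phi_h(z)-\Phi_{h_0}(z)|\le Ce^{2z}\|h^2-h_0^2\|_\infty .
\tag{2.4}
$$

We next choose $h_0$ so that $\Phi_{h_0}$ has a positive limit as $z\to+\infty$.

For $d=2$, take any nonzero even $h_0\in C_c^\infty(\mathbb R\setminus\{0\})$. Then

$$
\Phi_{h_0}(z)=\int K_{11}(y_1,e^{-2z}y_2)\,h_0^2\phi^2\,dy\longrightarrow\int\frac{h_0^2\phi^2}{4\pi y_1^2}\,dy>0 .
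$$

For $d=3$, let $h_0$ be $|y_1|^{2/3}$ times an even smooth cutoff equal to one near zero. Here $e^{2z}=m^{4/3}$. Dominated convergence and two integrations by parts in $x_1$ give

$$
\Phi_{h_0}(z)\longrightarrow\int\partial_1^2G_{11}\,|x_1|^{4/3}\phi^2\,dx=\frac49\int G_{11}\,|x_1|^{-2/3}\phi^2\,dx>0 .
$$

Normalize $\phi$ so that the limit is $1$. Fix $z_0$, independent of $Z$, such that $|\Phi_{h_0}-1|\le1/8$ on $[z_0,\infty)$. By (2.4), there is an even $h\in C_c^\infty(\mathbb R\setminus\{0\})$ with $|h|\le|h_0|$ and $|\Phi_h-\Phi_{h_0}|\le1/8$ on $(-\infty,z_0+Z]$.

Finally, replace $\chi=h\phi$ by $e^{z_0}\chi(e^{-z_0H}\cdot)$. This replaces $\Phi(z)$ by $\Phi(z+z_0)$. The first bound in (2.4) gives $C_0$ independently of $Z$. ∎

## 3. The initial field

### Parameters

Fix

$$
\varepsilon=\min\{10^{-3}/C_0,\ 1-d/q\},\qquad Z=12/\varepsilon,\qquad p=2d,
$$

and take $\chi$ from Lemma 3. Let $\Sigma=\operatorname{supp}\chi$, and let $\Sigma^+$ be a compact neighborhood of $\Sigma$ disjoint from $\{y'=0\}$. Choose $\Lambda\ge1$ such that

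$$
\Lambda^{-1}e^{-\kappa z}\le|(e^{zH}y)'|\le|e^{zH}y|\le\Lambda e^{-\kappa z}\qquad(y\in\Sigma^+,\ z\le Z).
\tag{3.1}
$$

Put $\rho=(10\Lambda)^{-2}$.

The last parameter is a small $\delta\in(0,1/100)$ with $e^\delta\rho^{\eta/2}\le1$. It will be decreased finitely many times. We set $\mu_0=\delta^2$.

**Convention.** In Sections 3 and 4, constants in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $d,\eta,\varepsilon,\chi,\Lambda$. They do not depend on $\delta$, $\mu$, time, the layer index $n$, or the number of layers.

For $n\ge0$ define

$$
\ell_n=\rho^n,\qquad \xi_n=\delta n-\frac1\varepsilon,\qquad
\sigma_n=e^{\varepsilon\xi_{n+1}}-e^{\varepsilon\xi_n},\qquad
\lambda_n=\delta^{-1}e^{(1+\kappa)\delta n}.
$$

Then

$$
\varepsilon\delta e^{\varepsilon\xi_n}\le\sigma_n\le2\varepsilon\delta e^{\varepsilon\xi_n},\qquad
\sum_{m<n}\sigma_m=e^{\varepsilon\xi_n}-e^{-1}.
\tag{3.2}
$$

### Layers

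On $\mathcal C$ set

$$
\psi_n=\sqrt2\,\lambda_n^{-1}\chi\sin(\lambda_ny_2),\qquad
b_n=\partial_2\psi_n\,e_1-\partial_1\psi_n\,e_2,\qquad
\bar b_n=\sqrt2\,\chi\cos(\lambda_ny_2)\,e_1 .
$$

Extend $b_n$ and $\bar b_n$ equivariantly. Then $b_n$ is smooth and divergence-free, and $\bar b_n$ is everywhere parallel to $e_1$. Define

$$
B_{0,n}(\ell_ne^{-\xi_nH}y)=\sigma_n^{1/2}e^{-\xi_nH}b_n(y),\qquad B_*=\sum_{n\ge0}B_{0,n}.
$$

Each $B_{0,n}$ is smooth, equivariant and divergence-free. By (3.1), the supports lie in disjoint annuli that shrink to the origin. Thus $B_*$ is compactly supported and smooth away from the origin.

Write

$$
B_{0,n}(\ell_ne^{-\xi_nH}y)=\sigma_n^{1/2}e^{-\xi_n}\beta_n^0(y),\qquad
\beta_n^0=\big(b_{n,1},\,e^{(1+\kappa)\xi_n}b_n'\big).
$$

Since $e^{(1+\kappa)\xi_n}\le\delta\lambda_n$ and $\lambda_n^{-1}\le\delta$, we have

$$
|\beta_n^0-\bar b_n|\lesssim\delta,\qquad
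|\partial_1^j(\nabla')^k\beta_n^0|\lesssim_{j,k}\lambda_n^k,\qquad
|b_{n,1}|\lesssim1,\qquad |b_n'|\lesssim\lambda_n^{-1}.
\tag{3.3}
$$

In particular, $|b_n\cdot\nabla\beta_n^0|\lesssim1$. The Lorentz force therefore has a bound that does not involve the frequency $\lambda_n$:

$$
|B_{0,n}\cdot\nabla B_{0,n}|=\sigma_ne^{-\xi_n}\ell_n^{-1}|b_n\cdot\nabla\beta_n^0|\lesssim\sigma_ne^{-\xi_n}\ell_n^{-1}.
\tag{3.4}
$$

### Regularity of $B_*$

By (3.3),

$$
|\nabla^kB_{0,n}|\le C_{k,\delta}\,e^{-(1-\varepsilon/2)\delta n}(\rho^ne^{-\delta n})^{-k}.
$$

The support has measure at most $|\Sigma|\rho^{dn}$. Interpolation between $L^r$ and $W^{k,r}$ gives, for $\gamma>0$ and $1\le r\le\infty$,

$$
\|B_{0,n}\|_{B^\gamma_{r,1}}\le C_{\gamma,\delta}\big[\rho^{d/r-\gamma}e^{(\gamma-1+\varepsilon/2)\delta}\big]^n .
$$

The bracket is less than one in each of these cases:

- $r=\infty$ and $\gamma=\alpha\in(0,1/2]$ is small enough;
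- $r=q$ and $\gamma=s\in(d/q,1)$ is close enough to $d/q$, because $\varepsilon\le1-d/q$;
- $r=2$ and $\gamma=d/2-\eta$, because $e^\delta\rho^\eta<1$.

So the series for $B_*$ converges in $C^\alpha\cap B^s_{q,\infty}\cap H^{d/2-\eta}$.

## 4. The cascade

Fix $N$ with $\xi_N>0$, and let $0<\mu\le\delta^2$. Let $(u,B)$ be the smooth solution of (2.1) with data $(0,\sum_{n\le N}B_{0,n})$, and let $X$ be its flow. Layer indices now range over $0,\dots,N$.

### Variables

The Cauchy formula gives $B=\sum B_n$, where $B_n\circ X=(\nabla X)B_{0,n}$. The field $B_n$ is supported in

$$
\Omega_n(t)=X(t,\ell_ne^{-\xi_nH}\Sigma).
$$

These sets are disjoint, and $|\Omega_n|=|\Sigma|\ell_n^d$. Define the force and the Stokes velocity of each layer by

$$
f_n=B_n\cdot\nabla B_n,\qquad U_n=G*f_n=\mathcal T(B_n\otimes B_n).
$$

Their sum is $U=\sum U_n=\mathcal T(B\otimes B)$.

By (2.2), $\nabla U_n(t,0)=k_n(t)H$ for a scalar $k_n$. Set

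$$
S_n=\sum_{m<n}k_m,\qquad S=S_{N+1},\qquad
z_n=-\xi_n+\int_0^tS_n,\qquad \zeta=\int_0^tS,\qquad \theta_n=\sigma_ne^{z_n}.
$$

For $y\in\Sigma$ and $x=X(t,\ell_ne^{-\xi_nH}y)$, define the normalized position $Y_n$, field $\beta_n$ and force $F_n$ by

$$
x=\ell_ne^{z_nH}Y_n(t,y),\qquad
B_n(t,x)=\sigma_n^{1/2}e^{z_n}\beta_n(t,y),\qquad
F_n=\frac{\ell_n^{1/2}\|f_n\|_p}{\theta_n}.
$$

Initially $Y_n=y$ and $\beta_n=\beta_n^0$. By (3.4) and $d/p=1/2$, we also have $F_n(0)\lesssim1$.

Finally, write

$$
w=u-U=w^{(0)}+w^{(1)},\qquad w^{(0)}=-e^{t\Delta/\mu^2}\big(U|_{t=0}\big).
$$

**Proposition 4.** *If $\delta$ is small enough, the smooth solution exists up to a time $t_N$ with $\zeta(t_N)=\xi_N$. On $[0,t_N]$ the following hold for all layers.*

- **(H1)** *If $\zeta\le\xi_n+1$, then $|z_n-(\zeta-\xi_n)|\le1$. If $\zeta\ge\xi_n+1$, then $0\le z_n\le Z$.*
- **(H2)** *$|z_{n+1}-z_n|\le1/10$ for $n<N$.*
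- **(H3)** *$|Y_n-y|+|\beta_n-\bar b_n|\le\delta^{1/2}$ on $\Sigma$, and $F_n\le F_n(0)+1$.*
- **(H4)** *$\|w^{(1)}\|_\infty+\|\nabla w^{(1)}\|_\infty+\|\nabla w^{(1)}\|_p\le1$.*

*Proof.* All these bounds hold strictly at $t=0$. Suppose they hold on an interval $I=[0,t_0]$ within the lifespan, and that $\zeta\le\xi_N$ on $I$. We improve each of them. Note that (H1) gives $z_n\le Z$ for every $n$.

**Step 1. The strain of one layer.** Since the flow preserves volume,

$$
k_n=\int K_{ij}B_{n,i}B_{n,j}\,dx=\sigma_ne^{2z_n}\int_\Sigma K_{ij}(e^{z_nH}Y_n)\,\beta_{n,i}\beta_{n,j}\,dy .
$$

By (2.3), the functions $K_{ij}(e^{zH}\cdot)$ are bounded in $C^1(\Sigma^+)$, uniformly for $z\le Z$. By (H3), replacing $(Y_n,\beta_n)$ with $(y,\bar b_n)$ changes the last integral by $O(\delta^{1/2})$.

On $\mathcal C$ we have $\bar b_n\otimes\bar b_n=\chi^2(1+\cos2\lambda_ny_2)\,e_1\otimes e_1$. One integration by parts shows that the cosine contributes $O(\lambda_n^{-1})=O(\delta)$. The other chambers are the same by symmetry. Hence

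$$
k_n=\sigma_n\big(\Phi(z_n)+O(\delta^{1/2}e^{2z_n})\big).
$$

For small $\delta$, Lemma 3 yields

$$
|k_n|\le2C_0\sigma_ne^{z_n}\ \text{ for all }n,\qquad
\tfrac12\sigma_n\le k_n\le2\sigma_n\ \text{ if }z_n\ge0.
\tag{4.1}
$$

**Step 2. Propagation of the cascade.** Call layer $n$ *active* when $\zeta\ge\xi_n+1$.

If $\xi_n\ge\zeta-1$, then (H1), (3.2), (4.1) and $C_0\varepsilon\le10^{-3}$ give

$$
\sum_{m\ge n}|k_m|\le4eC_0\varepsilon\,e^{\varepsilon\zeta}\sum_{m\ge n}\delta\,e^{-(1-\varepsilon)(\xi_m-\zeta)}
\le\frac1{60}\,e^{\varepsilon\zeta}e^{-(1-\varepsilon)(\xi_n-\zeta)}.
\tag{4.2}
$$

Suppose $\zeta\ge0$, and let $n_*$ be the first inactive index. Then $1\le n_*\le N$ and $\zeta-1<\xi_{n_*}\le\zeta$. By (3.2),

$$
\tfrac12e^{\varepsilon\zeta}\le\sum_{m<n_*}\sigma_m\le e^{\varepsilon\zeta}.
$$

Active layers have $z_m\ge0$, so (4.1) gives $\frac14e^{\varepsilon\zeta}\le S_{n_*}\le2e^{\varepsilon\zeta}$. By (4.2), the inactive layers contribute at most $\frac1{20}e^{\varepsilon\zeta}$ in absolute value. Therefore

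$$
\tfrac15e^{\varepsilon\zeta}\le\dot\zeta=S\le3e^{\varepsilon\zeta},\qquad
S_n\ge0\ \text{ for all }n,\qquad
S_n\le2e^{\varepsilon\xi_n}\ \text{ for active }n.
\tag{4.3}
$$

Since $\zeta(0)=0$, the function $\zeta$ is nonnegative and strictly increasing on $I$, and $t_0\le5/\varepsilon$. We may use $\zeta$ as a time variable.

While $\zeta\le\xi_n+1$, (4.2) and (4.3) give

$$
\Big|\frac{dz_n}{d\zeta}-1\Big|\le\frac1{12}e^{-(1-\varepsilon)(\xi_n-\zeta)}.
$$

Integration gives $|z_n-(\zeta-\xi_n)|\le1/2$.

Thus a layer becomes active with $z_n\in[1/2,3/2]$, unless it is already active at $t=0$, in which case $z_n(0)\in[1,1/\varepsilon]$. From then on,

$$
0\le\frac{dz_n}{d\zeta}\le10e^{-\varepsilon(\zeta-\xi_n)}.
$$

So $1/2\le z_n\le11/\varepsilon$ for active layers. This improves (H1).

By (H1), $e^{z_n}\simeq\min\{1,e^{\zeta-\xi_n}\}$. Combining this with (3.2) and (4.3) gives the key estimate

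$$
\int_I\theta_n\,dt\lesssim\delta\int_{\mathbb R}e^{\varepsilon(\xi_n-\zeta)}\min\{1,e^{\zeta-\xi_n}\}\,d\zeta\lesssim\delta .
\tag{4.4}
$$

Summing over $n$ at a fixed time gives

$$
\sum_n\theta_n\lesssim e^{\varepsilon\zeta}.
\tag{4.5}
$$

Finally, $z_{n+1}-z_n=-\delta+\int_0^tk_n=O(\delta)$ by (4.1) and (4.4). This improves (H2).

**Step 3. The Stokes velocity of one layer.** Put

$$
R_n=\ell_ne^{-\kappa z_n},\qquad A_n=\{R_n/\Lambda\le|x|\le\Lambda R_n\}.
$$

By (H3) and (3.1), $\Omega_n\subset A_n$ and $|x'|\ge R_n/\Lambda$ on $\Omega_n$. By (H1) and (H2),

$$
\ell_n\lesssim R_n,\qquad R_{n+1}\le\frac{R_n}{50\Lambda^2},\qquad
\frac12\le\frac{\theta_{n+1}}{\theta_n}\le2.
\tag{4.6}
$$

In particular, the annuli $A_n$ are well separated.

From (H3) and Hölder's inequality,

$$
\|f_n\|_p\lesssim\theta_n\ell_n^{-1/2},\qquad
\|f_n\|_1\lesssim\theta_n\ell_n^{d-1}\lesssim\theta_nR_n^{d-1}.
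\tag{4.7}
$$

Rearrangement gives $\||x-\cdot|^{1-d}\|_{L^{p'}(\Omega_n)}\lesssim\ell_n^{1/2}$ for every $x$, whatever the shape of $\Omega_n$. Together with the Calderón–Zygmund inequality, this yields

$$
\|\nabla U_n\|_\infty+\ell_n^{1/2}\|\nabla^2U_n\|_p\lesssim\theta_n .
\tag{4.8}
$$

For $|x|\ge2\Lambda R_n$, (4.7) gives $|\nabla U_n(x)|\lesssim\theta_n(R_n/|x|)^{d-1}$. Combining this with (4.8), and then integrating from $U_n(t,0)=0$, we obtain for all $x\ne0$

$$
|\nabla U_n(x)|+\frac{|U_n(x)|}{|x|}\lesssim\theta_n\Big(\frac{R_n}{|x|}\Big)^{1/2}.
\tag{4.9}
$$

**Step 4. Inertia.** Let $\tau=B\otimes B$. By (H1) and (H3), $|B_n|^2\lesssim\sigma_n\lesssim e^{\delta n}$. Hence

$$
\|\tau\|_r\lesssim\sum_ne^{\delta n}\rho^{dn/r}\lesssim1\qquad\text{for }1\le r\le\max\{2p,d/\eta\}.
\tag{4.10}
$$

It follows that $\|U\|_\infty+\|\nabla U\|_p+\|\nabla U\|_{2p}\lesssim1$. The same bound holds for $w^{(0)}$, and by (H4) for $w^{(1)}$. Therefore

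$$
\|u\|_\infty+\|\nabla u\|_p+\|\nabla u\|_{2p}\lesssim1.
\tag{4.11}
$$

Subtracting $-\Delta U=\mathbb P\operatorname{div}\tau$ from the projected momentum equation gives

$$
\partial_tw^{(1)}-\mu^{-2}\Delta w^{(1)}=-\mathcal N,\qquad w^{(1)}|_{t=0}=0,\qquad
\mathcal N=\partial_tU+\mathbb P(u\cdot\nabla u).
$$

By the induction equation,

$$
\partial_tU=-\partial_k\mathcal T(u_k\tau)+\mathcal T\big((\nabla u)\tau+\tau(\nabla u)^T\big).
$$

Since $|x|^{1-d}\in L^1+L^p$, we have $\|\mathcal TM\|_p\lesssim\|M\|_1+\|M\|_p$. Thus (4.10) and (4.11) imply

$$
\|\mathcal N\|_p\lesssim\|u\|_\infty\big(\|\tau\|_p+\|\nabla u\|_p\big)+\|\nabla u\|_p\|\tau\|_{p'}+\|\nabla u\|_{2p}\|\tau\|_{2p}\lesssim1 .
$$

The heat kernel estimates, with $d/(2p)=1/4$, bound the left side of (H4) by

$$
C\int_0^{5/\varepsilon}\Big[(\mu^2/t)^{1/4}+(\mu^2/t)^{3/4}+(\mu^2/t)^{1/2}\Big]dt\lesssim\mu^{1/2}\le\delta .
$$

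This improves (H4).

Maximal $L^p$ regularity for the heat equation gives $\|\nabla^2w^{(1)}\|_{L^p(I\times\mathbb R^d)}\lesssim\mu^2$. Also

$$
\|\nabla w^{(0)}\|_\infty\lesssim(\mu^2/t)^{1/4},\qquad \|\nabla^2w^{(0)}\|_p\lesssim(\mu^2/t)^{1/2}.
$$

Consequently,

$$
\int_I\omega\,dt\lesssim\delta,\qquad\text{where }\ \omega=\|\nabla w\|_\infty+\|\nabla^2w\|_p .
\tag{4.12}
$$

By (4.5) and (4.8), $\|\nabla U\|_\infty\lesssim e^{\varepsilon\zeta}$. Using this at time zero to bound $\nabla w^{(0)}$, we also get

$$
\|\nabla w\|_\infty\lesssim1,\qquad\|\nabla u\|_\infty\lesssim e^{\varepsilon\zeta}.
\tag{4.13}
$$

**Step 5. The flow seen by layer $n$.** Let

$$
v=u-S_nHx=\sum_{m<n}(U_m-k_mHx)+\sum_{m\ge n}U_m+w .
$$

We claim that

$$
\sup_{A_n}\Big(\frac{|v|}{R_n}+|\nabla v|\Big)+\ell_n^{1/2}\|\nabla^2v\|_{L^p(\Omega_n)}\lesssim\theta_n+\omega .
\tag{4.14}
$$

We estimate each term, using $\ell_n^{1/2}|\Omega_n|^{1/p}\simeq\ell_n\lesssim R_n$.

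- For $m<n$, (4.6) and (4.7) give $|\nabla^2U_m|\lesssim\theta_m/R_m$ on the ball $|x|\le\Lambda R_n$. By Taylor's formula, this term contributes $O(\theta_mR_n/R_m)$.
- For $m=n$, the contribution is $O(\theta_n)$ by (4.8) and (4.9).
- For $m>n$, (4.6) and (4.7) give $|\nabla^2U_m|\lesssim\theta_mR_m^{d-1}R_n^{-d}$ on $A_n$. With (4.9), the contribution is $O(\theta_m(R_m/R_n)^{1/2})$.
- The term $w$ contributes $O(\omega)$, since $w(t,0)=0$ and $\ell_n\le1$.

By (4.6), layer $m$ contributes $O(\theta_n(2/7)^{|m-n|})$. Summing over $m$ proves (4.14).

**Step 6. The layers keep their shape.** Follow a trajectory $x(t)\in\Omega_n(t)$.

*Position.* We have $\dot Y_n=\ell_n^{-1}e^{-z_nH}v(x)$. The transverse components satisfy

$$
|\dot Y_n'|\le|v(x)|/R_n\lesssim\theta_n+\omega.
$$

For the first component we use the symmetry. The segment from $(0,x')$ to $x$ lies in $A_n$, and $v_1(0,x')=0$. So $|v_1(x)|\lesssim|x_1|(\theta_n+\omega)$. Since $|x_1|\lesssim\ell_ne^{z_n}$, this gives $|\dot Y_{n,1}|\lesssim\theta_n+\omega$.

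*Field.* The induction equation becomes

$$
\dot\beta_n=S_n(H-\mathrm{Id})\beta_n+(\nabla v)\beta_n .
$$

Here $S_n\ge0$, the matrix $H-\mathrm{Id}$ is negative semidefinite, and $(H-\mathrm{Id})\bar b_n=0$. Therefore

$$
\frac d{dt}|\beta_n-\bar b_n|\le|\nabla v|\,|\beta_n|\lesssim\theta_n+\omega .
$$

*Force.* The material derivative $D_t=\partial_t+u\cdot\nabla$ commutes with $B_n\cdot\nabla$. Hence

$$
D_tf_n=(\nabla u)f_n+B_{n,i}B_{n,j}\,\partial_i\partial_ju .
$$

Since $S_n\ge0$, $H\le\mathrm{Id}$ and $\nabla^2u=\nabla^2v$,

$$
D_t|f_n|\le(S_n+|\nabla v|)|f_n|+|B_n|^2|\nabla^2v| .
$$

Now $\dot\theta_n=S_n\theta_n$ and $|B_n|^2\lesssim\sigma_ne^{2z_n}\lesssim\theta_n$. Taking $L^p$ norms and using (4.14) and (H3), we get

$$
\dot F_n\le C(\theta_n+\omega)(F_n+1)\lesssim\theta_n+\omega .
$$

Integrate these three estimates in time. By (3.3), (4.4) and (4.12),

$$
|Y_n-y|+|\beta_n-\bar b_n|\le C\delta,\qquad F_n\le F_n(0)+C\delta .
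$$

This improves (H3) for small $\delta$.

**Conclusion.** There are finitely many layers, and all the quantities above are continuous in time. At a time when $\zeta=\xi_n+1$, both alternatives of (H1) hold strictly. So (H1)–(H4) persist as long as the solution exists and $\zeta\le\xi_N$.

During this time $B$ and $\nabla u$ are bounded, by (H1), (H3) and (4.13). The smooth solution therefore cannot break down. By (4.3), $\zeta$ reaches $\xi_N$ at a time $t_N\le5/\varepsilon$. ∎

### Consequences

All estimates in the proof hold on $[0,t_N]$. By (4.3), the derivative of $e^{-\varepsilon\zeta}$ lies in $[-3\varepsilon,-\varepsilon/5]$. Thus

$$
e^{-\varepsilon\zeta(t)}\simeq t_N-t+e^{-\varepsilon\xi_N},\qquad
\frac{1-e^{-\varepsilon\xi_N}}{3\varepsilon}\le t_N\le\frac5\varepsilon .
\tag{4.15}
$$

For small $\delta$, (H3) and $\lambda_n\ge1/\delta$ give $\|\beta_n\|_\infty\simeq1$. Hence

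$$
\|B\|_\infty^2\simeq\max_n\sigma_ne^{2z_n}\simeq\delta e^{\varepsilon\zeta}.
\tag{4.16}
$$

Since $\partial_1u_1(t,0)=S+\partial_1w_1(t,0)$, (4.3) and (4.13) give

$$
\tfrac15e^{\varepsilon\zeta}-C\le\|\nabla u\|_\infty\lesssim e^{\varepsilon\zeta}.
\tag{4.17}
$$

By (4.10), $\|\nabla U\|_{d/\eta}\lesssim1$. On $\Omega_n$ we have

$$
|x|^\eta|B|\lesssim\sigma_n^{1/2}\ell_n^\eta e^{(1-\kappa\eta)z_n}\lesssim1.
$$

Also $\sum\theta_nR_n^{1/2}\lesssim\sum\sigma_n\ell_n^{1/2}\lesssim1$. With Morrey's inequality, (4.9), (4.11) and (4.13), these three bounds give

$$
\|u\|_{C^{1-\eta}}\lesssim1,\qquad |B|\lesssim|x|^{-\eta},\qquad|\nabla u|\lesssim1+|x|^{-1/2}.
\tag{4.18}
$$

## 5. Proof of Theorem 1 and Corollary 2

The parameter $\delta$ is now fixed. In the compactness and regularity arguments below, constants may depend on $\delta$ and $\mu$, but not on $N$.

### Standard linear estimates

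Define

$$
\mathcal LM(t)=\mu^{-2}\int_0^te^{(t-t')\Delta/\mu^2}\,\mathbb P\operatorname{div}M(t')\,dt'.
$$

Then $u=\mathcal L(B\otimes B-\mu^2u\otimes u)$. We use the following facts on bounded time intervals, for integers $k\ge0$. For the first two, see [BCD, Chapters 2 and 3].

**(E1)** $\|\mathcal LM(t)\|_{C^{k+1,\alpha}}\le C\sup_{t'\le t}\|M(t')\|_{C^{k,\alpha}}$.

**(E2)** Suppose $\partial_tb+v\cdot\nabla b=b\cdot\nabla v$ and $\|\nabla v\|_\infty+\|b\|_\infty\le L$. Then

$$
\|b(t)\|_{C^{k,\alpha}}\le C_L\Big(\|b(0)\|_{C^{k,\alpha}}+\int_0^t\|\nabla v\|_{C^{k,\alpha}}\Big).
$$

**(E3)** By the Oseen kernel bounds, the $k$-th spatial derivatives of the kernel of $\mathcal L$ are $O((|x|+\sqrt t)^{-d-1-k})$. So if $M$ is bounded in $L^\infty_tL^1_x$, all spatial derivatives of $\mathcal LM$ are bounded at any fixed positive space-time distance from $\operatorname{supp}M$.

Estimates (E1) and (E2) also hold with $B^s_{q,\infty}$ and $B^{s+1}_{q,\infty}$, $0<s<1$, in place of $C^{k,\alpha}$ and $C^{k+1,\alpha}$.

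### Passing to the limit

Denote the solutions of Section 4 by $(u^N,B^N)$. By (4.15), along a subsequence,

$$
t_N\to T\in[1/(3\varepsilon),\,5/\varepsilon].
$$

Fix $T'<T$. For large $N$, (4.11) and (4.15)–(4.17) bound $\|u^N\|_{W^{1,\infty}}+\|B^N\|_\infty$ on $[0,T']$. The energy inequality bounds both fields in $L^2$. By (E1) and (E2),

$$
\|u^N(t)\|_{C^{1,\alpha}}\le C+C\sup_{t'\le t}\|B^N(t')\|_{C^\alpha},\qquad
\|B^N(t)\|_{C^\alpha}\le C+C\int_0^t\|u^N\|_{C^{1,\alpha}} .
$$

Gronwall's inequality gives uniform bounds in $C^{1,\alpha}\times C^\alpha$ on $[0,T']$. The same argument bounds $B^N$ in $B^s_{q,\infty}$, because $u^N\otimes u^N$ is bounded in $W^{1,q}$.

The equations bound the time derivatives in $H^{-2}$. By the Arzelà–Ascoli theorem and a diagonal argument, a subsequence of $(u^N,\nabla u^N,B^N)$ converges locally uniformly on $[0,T)\times\mathbb R^d$. The quadratic terms also converge weakly in $L^2$, so the pressure formula passes to the limit. The limit is a $C^\alpha$ solution of (2.1) with data $(0,B_*)$.

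The fields $B^N$ are supported in a fixed ball, so their supremum norms converge. The lower bound in (4.17) comes from the value of $\nabla u^N$ at the origin, so it also passes to the limit. After undoing the rescaling, (4.15)–(4.18) become (1.2) and (1.3), with constants independent of $\mu$. By Proposition 5 below, this solution is unique. By (1.2), it cannot be continued.

### Smoothness away from the origin

We work on $[0,t_N]$ and drop the superscript $N$. Suppose that $u$ is bounded in $C^{k,\alpha}(\{|x|>r\})$ for every $r>0$, uniformly in $N$ and $t$. This holds for $k=0$ by (4.11). A cutoff, (E1) and (E3) then bound $\mathcal L(u\otimes u)$ in $C^{k+1,\alpha}(\{|x|>r\})$ for every $r>0$.

Fix $n$. The annulus

$$
A_n^+=\{R_n/(2\Lambda)\le|x|\le2\Lambda R_n\}
$$

lies at distance at least $c\ell_n$ from the origin and from all other layers. Since $u$ is bounded, the same holds for the space-time distance. By (E3), $u-\mathcal L(B_n\otimes B_n)$ is bounded in $C^{k+1,\alpha}(A_n^+)$.

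In the equation for $B_n$, we may multiply $u$ by a cutoff supported in $A_n^+$ and equal to one near $A_n$. The resulting velocity is uniformly Lipschitz and $B_n$ is uniformly bounded, by (4.18). Now (E1), (E2) and Gronwall's inequality bound $B_n$ in $C^{k,\alpha}$, with a constant depending on $n$ and $k$.

By (4.6), only a bounded number of layers ever meet $\{|x|>r/2\}$. So (E1) and (E3) bound $u$ in $C^{k+1,\alpha}(\{|x|>r\})$. This closes the induction. The bounds pass to the limit, and Theorem 1 is proved. ∎

### Proof of Corollary 2

For part 1, choose $\eta$ with $\gamma\le d/2-\eta$. Apply the symmetry $(u,B)\mapsto\lambda(u,B)(\lambda^2t,\lambda x)$ of (1.1), with $\lambda\ge1$. The new datum has $H^\gamma$ norm at most $C\lambda\mu\,\lambda^{-\eta}$, and its blow-up time is at most $C(\lambda\mu)^{-2}$. Fix $\lambda\mu$ large and let $\lambda\to\infty$.

For part 2, use the truncated solutions of Section 4. At time $t_N$, (4.16) gives $\|B^N\|_\infty^2\simeq\delta e^{\varepsilon\xi_N}\to\infty$. Then undo the rescaling. ∎

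## 6. Uniqueness

The Lagrangian strategy below follows [Co, CL].

**Proposition 5.** *Two $C^\alpha$ solutions of (1.1) with the same data coincide.*

*Proof.* It suffices to prove this on a short time interval, since the argument can then be restarted.

For either solution, $M=u\otimes u-B\otimes B$ is bounded in $C^\alpha\cap L^2$. Hence $P$ is bounded in $L^2\cap L^\infty$, and the heat equation gives $u\in L^2_tH^1$.

Let $X$ be the flow. Shorten the interval so that $\|\nabla X-\mathrm{Id}\|_\infty\le1/2$. Put

$$
A=(\nabla X)^{-1},\qquad V=u\circ X,\qquad Q=P\circ X.
$$

Because $u$ is Lipschitz, the linear induction equation has the unique solution $B\circ X=(\nabla X)B_0$. Changing variables in the weak momentum equation gives

$$
\partial_tV=\operatorname{div}\big(\nabla V\,AA^T-QA^T+(\nabla X\,B_0)\otimes B_0\big),\qquad
\operatorname{tr}(\nabla V\,A)=0 .
$$

Use superscripts $1,2$ for the two solutions and a tilde for differences. We have $\tilde V\in L^2_tH^1$ and $\partial_t\tilde V\in L^2_tH^{-1}$, so we may test the difference equation with $\tilde V$. Using

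$$
|\tilde A|\le C|\nabla\tilde X|,\qquad \operatorname{tr}(\nabla\tilde V\,A^2)=-\operatorname{tr}(\nabla V^1\tilde A),
$$

we obtain

$$
\frac d{dt}\|\tilde V\|_2^2+c\|\nabla\tilde V\|_2^2\le C\|\nabla\tilde X\|_2\big(\|\nabla\tilde V\|_2+\|\tilde Q\|_2\big).
\tag{6.1}
$$

It remains to estimate $\tilde Q$. Let

$$
\mathcal R=(-\Delta)^{-1}\operatorname{div}\operatorname{div},\qquad
\mathcal R_Xg=\big(\mathcal R(g\circ X^{-1})\big)\circ X.
$$

Then $Q=\mathcal R_X(M\circ X)$, and $\mathcal R_X$ is bounded on $L^2$.

Each component of $\mathcal R$ is a constant $c_0$ plus a principal value convolution with a smooth kernel $J$ of degree $-d$ and zero spherical mean. With a smooth radial cutoff, split $J=J_0+J_1$, where $J_0$ is supported in $|x|\le2$ and $J_1$ in $|x|\ge1$. Since $X$ preserves volume,

$$
\mathcal R_Xg(a)=c_0g(a)+\int J_0\big(X(a)-X(b)\big)\big(g(b)-g(a)\big)\,db+\int J_1\big(X(a)-X(b)\big)g(b)\,db .
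$$

The vectors $X^i(a)-X^i(b)$, $i=1,2$, both lie within $|a-b|/2$ of $a-b$. The mean value theorem therefore gives

$$
|(\mathcal R_{X^2}-\mathcal R_{X^1})g(a)|\le C\|g\|_{C^\alpha}\int\frac{|\tilde X(a)-\tilde X(a-h)|}{|h|^{d+1}}\min\{1,|h|^\alpha\}\,dh .
$$

Also $\|\tilde X-\tilde X(\cdot-h)\|_2\le\min\{|h|,2\}\|\tilde X\|_{H^1}$. By Minkowski's inequality, the right side above has $L^2$ norm at most $C\|g\|_{C^\alpha}\|\tilde X\|_{H^1}$.

Take $g=M^1\circ X^1$, and note that $|M^2\circ X^2-M^1\circ X^1|\le C(|\tilde V|+|\nabla\tilde X|)$. This gives

$$
\|\tilde Q\|_2\le C\big(\|\tilde V\|_2+\|\tilde X\|_{H^1}\big).
$$

Since $\partial_t\tilde X=\tilde V$, (6.1) and Young's inequality show that $E=\|\tilde V\|_2^2+\|\tilde X\|_{H^1}^2$ satisfies $\dot E\le CE$. As $E(0)=0$, the solutions coincide. ∎

## References

[AZ] H. Abidi, P. Zhang, *On the global solution of a 3-D MHD system with initial data near equilibrium*, Comm. Pure Appl. Math. 70 (2017).

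[BC] J. Bang, A. Cheskidov, *Sharp finite-time blow-up for unforced axisymmetric Euler without swirl via multiscale data*, arXiv:2611.18151.

[BCD] H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

[BGG] Y. Ban, B. Guo, M. Guo, *Magnetic norm inflation at the $\ell^1$ Besov endpoint for viscous non-resistive incompressible MHD*, arXiv:2609.17192.

[Ch] J.-Y. Chemin, *Perfect Incompressible Fluids*, Oxford University Press, 1998.

[CL] P. Constantin, J. La, *Note on Lagrangian–Eulerian methods for uniqueness in hydrodynamic systems*, Adv. Math. 345 (2019).

[CMRR] J.-Y. Chemin, D. McCormick, J. Robinson, J. Rodrigo, *Local existence for the non-resistive MHD equations in Besov spaces*, Adv. Math. 286 (2016).

[CMZ] D. Córdoba, L. Martínez-Zoroa, F. Zheng, *Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\mathbb R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$*, Ann. PDE 11 (2025).

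[CNY] Q. Chen, Y. Nie, W. Ye, *Sharp ill-posedness for the non-resistive MHD equations in Sobolev spaces*, J. Funct. Anal. 286 (2024).

[Co] P. Constantin, *Lagrangian–Eulerian methods for uniqueness in hydrodynamic systems*, Adv. Math. 278 (2015).

[E] T. Elgindi, *Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\mathbb R^3$*, Ann. of Math. 194 (2021).

[F1] C. Fefferman, D. McCormick, J. Robinson, J. Rodrigo, *Higher order commutator estimates and local existence for the non-resistive MHD equations and related models*, J. Funct. Anal. 267 (2014).

[F2] C. Fefferman, D. McCormick, J. Robinson, J. Rodrigo, *Local existence for the non-resistive MHD equations in nearly optimal Sobolev spaces*, Arch. Ration. Mech. Anal. 223 (2017).

[H] D. Hoff, *Global solutions of the Navier–Stokes equations for multidimensional compressible flow with discontinuous initial data*, J. Differential Equations 120 (1995).

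[I] *Instantaneous blowup and non-uniqueness of smooth solutions of MHD*, arXiv:2604.08684.

[KS] A. Kiselev, V. Šverák, *Small scale creation for solutions of the incompressible two-dimensional Euler equation*, Ann. of Math. 180 (2014).

[Li] Y. Li, *Local well-posedness for the non-resistive MHD equations in optimal Sobolev spaces*, arXiv:1807.01206.

[LR] Z. Lei, X. Ren, *A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing*, arXiv:2611.41379.

[LTY] J. Li, W. Tan, Z. Yin, *Local existence and uniqueness for the non-resistive MHD equations in homogeneous Besov spaces*, Adv. Math. 317 (2017).

[LXZ] F. Lin, L. Xu, P. Zhang, *Global small solutions of 2-D incompressible MHD system*, J. Differential Equations 259 (2015).

[R] *Recent AI constructions of Navier–Stokes singularities viewed in the light of classical vortex dynamics*, arXiv:2612.09131.

[ST] M. Sermange, R. Temam, *Some mathematical questions related to the MHD equations*, Comm. Pure Appl. Math. 36 (1983).

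[W] Y. Wang, *Magnetic norm inflation below the velocity regularity threshold for viscous non-resistive MHD*, arXiv:2611.01124.
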